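\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Hypothesis}{Hypothesis $(H_n)$}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}

\title{Scaling relations and hyperuniformity for the stationary state of the Oslo rice pile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two scaling relations predicted for the one-dimensional Oslo model. The variance of the height of the stationary pile, the finite-size correction to its mean slope and the second moment of the avalanche size are shown to be governed by a single exponent. In the usual notation, $\zeta=2(1-1/\nu)$ and $\nu=1/(3-D)$. The relations are unconditional and take the form of an equivalence between power bounds, with no logarithmic loss. The proof needs the strict inequality $\zeta<1$, which we also establish. In particular, the stationary state is hyperuniform.
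\end{abstract}

\section{Introduction}

The Oslo model \cite{oslo} describes a pile on the sites $1,\dots,L$. Site $i$ carries an integer slope $z_i\ge0$ and a threshold in $\{1,2\}$. If the slope exceeds the threshold, the site topples:
\begin{equation}\label{rule}
z_i\to z_i-2,\qquad z_{i\pm1}\to z_{i\pm1}+1.
\end{equation}
The unit sent to site $0$ is lost, and the unit sent to site $L+1$ is returned to $L$. After every toppling the threshold is resampled, and it equals $2$ with probability $p\in(0,1)$. One step of the dynamics increases $z_1$ by one and topples until all sites are stable. Physically, grains are dropped next to a wall and fall off the pile at its other end. The height at the wall is $H_L=z_1+\dots+z_L$, and the number $S_L$ of topplings in one step is the size of the avalanche. We always consider these variables in the stationary regime, where $\E S_L=L$.

This is one of the simplest models of self-organized criticality with non-trivial exponents in dimension one. One expects that, for some critical slope $\rho$,
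\begin{equation}\label{exps}
\Var H_L\approx L^{\zeta},\qquad \rho-\frac{\E H_L}{L}\approx L^{-1/\nu},\qquad \frac{\E S_L^2}{\E S_L}\approx L^{D}.
\end{equation}
On the basis of scaling arguments and of very large simulations, Grassberger, Dhar and Mohanty \cite[eqs.~(8) and (23)]{gdm} predicted that
\begin{equation}\label{rel}
\zeta=2\Big(1-\frac1\nu\Big),\qquad \nu=\frac1{3-D},\qquad \zeta<1,
\end{equation}
and conjectured that $\nu=4/3$. The inequality $\zeta<1$ is called hyperuniformity, and is believed to be typical of critical absorbing states \cite{hl}. The model can be rewritten as an elastic line at its depinning threshold \cite{pb,pr,sw}, and the second identity is then the counterpart of a relation of Narayan and Fisher \cite{nf}.

Few facts have been proved. The recurrent configurations were described in \cite{cc}. Dhar \cite{dhar} showed that the model is abelian, and that it reaches its unique stationary law exactly after $L(L+1)$ steps. For the related activated random walk on a line, the stationary density was identified in \cite{hjj} (see also \cite{forien}), and local regularity and heavy tails of avalanches were obtained in \cite{jjm}. We know of no published proof of any of the statements in \eqref{rel}.

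\medskip

Here we prove all three. More precisely, for every $\chi\in(0,1/2)$ the bounds
\begin{equation}\label{three}
\Var H_L=O(L^{2\chi}),\qquad \rho L-\E H_L=O(L^\chi),\qquad \E S_L^2=O(L^{3+\chi})
\end{equation}
are equivalent, and they hold for some $\chi<1/2$. Thus \eqref{rel} is true when the exponents in \eqref{exps} are defined through the infimum of the $\chi>0$ for which the corresponding bound holds. We do not determine this infimum, nor do we bound it from below.

The starting point is that $H_L$ is distributed as the largest velocity that a lattice path can gain in $L$ steps, when its acceleration is limited by an i.i.d.\ field. We show that an exponential tail bound for this gain improves by a factor two as soon as the gain, at a slightly smaller scale, is concentrated in probability. Each bound in \eqref{three} provides such concentration. For the third one the reason is that a lucky path overtakes a whole interval of slower paths, and the skipped region is one large avalanche. To start the iteration we need an exponent below $1/2$. If the Doob martingale of the gain had a quadratic variation of diffusive size, it would have Gaussian lower tails on most time intervals at most scales. But a path can avoid a bad region in many independent ways, and this makes the lower tails thinner than Gaussian.

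Several tools come from first and last passage percolation. The Doob martingale was used by Kesten \cite{kesten}, and the counting of box sequences is that of greedy lattice animals \cite{cggk}. The improvement of tails by subdivision and by disjoint strips follows Ganguly and Hegde \cite{gh}. The step from the second bound in \eqref{three} to the first adapts an idea of Auffinger, Damron and Hanson \cite{adh}. For rotationally invariant first passage percolation, scaling relations and a power improvement of the linear variance bound are due to Basu, Sidoravicius and Sly \cite{bss1,bss2}. They also argue by induction on scales, and their gain comes from disorder chaos.

\medskip

{\em Organization of the paper:} Section \ref{s2} sets up the path representation, and Section \ref{s3} contains the a priori bounds. In Section \ref{s4} we state the main results and reduce them to five propositions, proved in Sections \ref{s5}, \ref{s6} and \ref{s7}. Section \ref{s8} treats windows inside the pile. Appendix \ref{app} recalls the least action principle.

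\section{Assumptions and notations}\label{s2}

Let $\omega(t,x)$, $(t,x)\in\Z^2$, be i.i.d.\ thresholds. We call $\omega(t,\cdot)$ the column $t$, and $\F_t$ is generated by the columns $1,\dots,t$. A {\em path} on $[s,s']$ is a sequence of integers $\gamma_t$, with velocities $v_t=\gamma_{t+1}-\gamma_t$ and accelerations $v_t-v_{t-1}$. It is {\em admissible} if
\[v_t-v_{t-1}\le\omega(t,\gamma_t),\qquad s<t<s'.\]
Paths are admissible unless we say otherwise. The {\em state} of $\gamma$ at time $t$ is $(\gamma_t,v_t)$. A path is {\em issued from} $(x,v)$ at time $s$ if $\gamma_s=x$ and $v_s\le v$. A path issued from the state of $\gamma$ at time $t$ can be glued to the part of $\gamma$ before $t$.

The law of $\omega$ is invariant under time reversal and under any deterministic shift of each column. In particular, adding to all paths an integer affine function, or an integer multiple of $r_t(u)=(u-t)_+$, only changes the constraint at the kink, in law. We call these transformations {\em shears}.

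Every sequence with accelerations at most $1$ is admissible, and so is the minimum of two admissible paths. Hence there is a {\em minimal} path between any two endpoints. Its restrictions are minimal, and it lies below every path whose endpoints are at least as high. The next lemma is proved in Appendix \ref{app}.

\begin{Lemma}\label{odo}
For each $N\in\Z$ there is a smallest path $u^N$ on $[0,L+1]$ with $u^N_0=N$ and $u^N_{L+1}=u^N_L$. It is minimal and nondecreasing in $N$, and $u^N\le\gamma$ on $[1,L]$ whenever $\gamma_0\ge N$ and $\gamma_{L+1}\ge\gamma_L$. Its accelerations lie in $\{0,1,2\}$ and have the stationary law of $(z_1,\dots,z_L)$. Moreover, $S(N)=\sum_{t=1}^L(u^{N+1}_t-u^N_t)$ has the law of $S_L$.
\end{Lemma}

Let $F_n(x,v)$ be the maximum of $v_n-v$ over the paths issued from $(x,v)$ at time $0$, and let $F_n=F_n(0,0)$. We have $N-u^N_1\ge k$ if and only if some path issued from $(N,-k)$ has $v_L\ge0$. After a shear this gives
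\begin{equation}\label{HF}
H_L\overset{d}{=}F_L.
\end{equation}
By gluing, $\E F_n$ is superadditive. We set
\[\rho=\lim_n\frac{\E F_n}n\in[1,2],\qquad d_n=\rho n-\E F_n\ge0 .\]

The martingale $M_t=\E[F_n|\F_t]$ satisfies
\begin{equation}\label{incr}
|M_t-M_{t-1}|\le1.
\end{equation}
Indeed, $F_n$ lies between the values obtained by setting column $t$ identically equal to $1$ and to $2$. By the shear $r_t$, their conditional means given $\F_{t-1}$ differ by exactly $1$. In particular, $F_n/n\to\rho$ in probability.

The {\em excess} of a path issued from $(x,v)$ at time $s$ is $e_u=v_{s+u}-v-\rho u$. The {\em moving coordinates} of a state $(x,v)$ at time $t$ are $y=x-\rho t(t-1)/2$ and $w=v-\rho t$. A {\em parabola} is a real sequence with constant acceleration $\rho$.

A {\em gauge} of index $a\in(0,1/2]$ is a function $\si:[1,\infty)\to[2,\infty)$ such that
\[k^a\le\si(kn)/\si(n)\le k^{1/2},\qquad k,n\ge1.\]
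An {\em $n$-box} is a set of states whose position and velocity range over half-open intervals of lengths $n\si(n)$ and $\si(n)$. We define
\[U_n=\max_\gamma\max_{t\le n}e_t,\qquad Z_n=\sup_\gamma\max_{t\le n}\Big(\max_{u\le t}|e_u|-2(e_t)_-\Big),\qquad \Delta_n=\min_\gamma\max_{t\le n}|e_t|.\]
In $U_n$ and $Z_n$ the paths are issued from states of the box $[0,n\si(n))\times[0,\si(n))$, and in $\Delta_n$ they are issued from $(0,0)$. We have $0\le U_n\le Z_n\le n$ and $\Delta_n\le n$. By shears, the variables $U,Z$ attached to any other $n$-box, at any time, are stochastically dominated by $U_n,Z_n$.

For an $n$-box at time $t$, let $U^*$ be the maximum of $v_t-v_{t-u}-\rho u$, over $u\le n$ and over the paths whose state at time $t$ lies in the box. It depends on the columns in $(t-n,t]$. By time reversal, $\P(U^*>r)\le2\P(U_n>r)$.

For dyadic $n$, that is for powers of two, we consider the following condition on a gauge.

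\begin{Hypothesis}
For every $K\ge1$, $\ \P(U_n>K\si(n))\le e^{-K}$ and $\P(\Delta_n>K\si(n))\le e^{-K}$.
\end{Hypothesis}

It is trivially true if $\si(n)\ge n$. It implies $d_n\le2\si(n)$, because
\begin{equation}\label{sand}
-\Delta_n\le F_t-\rho t\le U_n,\qquad t\le n.
\end{equation}
The letters $c,C$ denote positive constants. Unless we say otherwise, they depend at most on the index of the gauge.

\section{A priori bounds for admissible paths}\label{s3}

Fix $n$ and write $\si=\si(n)$. We tile the states at each time $qn$ by the boxes
\[\{y\in[i,i+1)\,n\si,\ w\in[j,j+1)\,\si\},\qquad (i,j)\in\Z^2 .\]
For a path issued at time $0$ from a state of the box $b_0=(0,0)$, let $b_q=(i_q,j_q)$ be the box of its state at time $qn$, for $q\geq1$.

\begin{Lemma}\label{animal}
Assume $(H_n)$. For each box $b$ at time $qn$, let $\xi_q(b)\ge0$ depend on the columns in $(qn,(q+1)n]$ and satisfy $\E e^{\xi_q(b)}\le2$. For $k\ge1$ and $x\ge0$, with probability at least $1-e^{-x}$, all the paths above satisfy
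\[\sum_{q<k}\xi_q(b_q)+\frac G\si\le C(k+x)+\frac{(e_{kn})_-}{4\si},\qquad G:=\sum_{q<k}\big(U(b_q)+U^*(b_{q+1})\big).\]
The constant $C$ is absolute.
\end{Lemma}

\begin{proof}
A sequence of boxes is determined by its jumps $J_q=(i_{q+1}-i_q-j_q,\,j_{q+1}-j_q)$. For a deterministic sequence, the variables $\xi_q(b_q)+(U(b_q)+U^*(b_{q+1}))/\si$ are independent. By H\"older's inequality their exponential moments of order $1/6$ are bounded. We sum over all sequences with the weights $\exp(-\sum|J_q|_1/120)$ and apply Markov's inequality. With probability at least $1-e^{-x}$, every sequence then satisfies
\begin{equation}\label{an1}
\sum\xi_q(b_q)+G/\si\le C(k+x)+\tfrac1{20}\sum|J_q|_1.
\end{equation}
For a path, let $g_q$ be the increment of the excess over block $q$, with $g_0=e_n$. Within this block the partial increments lie between $g_q-U^*(b_{q+1})$ and $U(b_q)$. Hence
\[|J_q|_1\le C+\big(2|g_q|+U(b_q)+U^*(b_{q+1})\big)/\si.\]
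Since $\sum|g_q|\le2G-e_{kn}$, we get $\sum|J_q|_1\le Ck+(5G+2(e_{kn})_-)/\si$. Inserting this in \eqref{an1} proves the lemma.
\end{proof}

\begin{Lemma}\label{tails}
If $(H_n)$ holds, then for integers $k\ge1$ and $x\ge0$
\begin{equation}\label{t1}
\P\big(Z_{kn}\vee\Delta_{kn}>C\si(n)(k+x)\big)\le e^{-x}.
\end{equation}
If $m$ is dyadic and $(H_n)$ holds for all dyadic $n<m$, then
\begin{equation}\label{t2}
\P\big(Z_m\vee\Delta_m>K\si(m)\big)\le C\exp(-cK^{1/(1-a)}).
\end{equation}
The constants are absolute.
\end{Lemma}

\begin{proof}
By gluing, $\Delta_{kn}$ is at most a sum of $k$ independent copies of $\Delta_n$. This proves \eqref{t1} for $\Delta$. In Lemma \ref{animal} we have $e_{kn}-G\le e_u\le G$ for all $u\le kn$, and a $kn$-box is covered by $4k^2$ boxes of scale $n$. So the bound \eqref{t1} holds for
\[Z'=\sup_\gamma\Big(\max_{u\le kn}|e_u|-2(e_{kn})_-\Big).\]
Now stop at the first time $t$ at which some path makes the expression defining $Z_{kn}$ exceed $r$. With conditional probability at least $1/2$, this path can be continued up to time $kn$ with its excess changing by at most $Ck\si(n)$. Thus $\P(Z_{kn}>r)\le2\P(Z'>r-3Ck\si(n))$, and \eqref{t1} follows.

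For \eqref{t2}, take $x=k$ dyadic and comparable to $cK^{1/(1-a)}$, and use $\si(m/k)\le k^{-a}\si(m)$. If this $k$ exceeds $m$, then $K\si(m)\ge m$ and the event is empty.
\end{proof}

The next lemma replaces a small box by a single state.

\begin{Lemma}\label{over}
Let $l=\theta n\le n$ be dyadic, and assume $(H_l)$. For every $l$-box $b$ at time $0$ there is a variable $F_n'$, distributed as $F_n$, such that
\[\P\Big(\max_{(x,v)\in b}F_n(x,v)>F'_n+6\theta^{a/2}\si(n)\Big)\le2\exp(-\theta^{-a/2}).\]
\end{Lemma}

\begin{proof}
We may take $b=[0,l\si(l))\times[0,\si(l))$. Put $r=\theta^{-a/2}\si(l)\le\theta^{a/2}\si(n)$ and $v'=\lceil2r+3\si(l)\rceil\le6r$. Outside an event of the stated probability, $U_l\le r$ and some path $\pi$ issued from $(-1,v')$ has $|e_t|\le r$ for $t\le l$. This path gains at least $2\si(l)$ per step on any path $\gamma$ issued from $b$. So there is a first time $s\le l$ with $\pi_s\ge\gamma_s$. The sequence $\pi_0,\dots,\pi_{s-1},\gamma_s,\gamma_{s+1},\dots$ is admissible and issued from $(-1,v')$. We take $F_n'=F_n(-1,v')$.
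\end{proof}

Let $\Gamma$ be the minimal path on $[0,m]$ between two deterministic endpoints, and let $P$ be the parabola with the same endpoints. Put
\[\alpha^-=P_1-\Gamma_1,\qquad\alpha^+=P_{m-1}-\Gamma_{m-1}.\]
Thus $\Gamma$ enters slower than $P$ by $\alpha^-$, and exits faster than $P$ by $\alpha^+$.

\begin{Lemma}\label{steer}
We have $\P(\alpha^-\wedge\alpha^+<-K\si(m))\le C\exp(-cK^\beta)$ in the following two cases.
\begin{enumerate}
\item $(H_n)$ holds for all dyadic $n$, and $\beta=1$.
\item The gauge has index $2/5$, $(H_n)$ holds for all dyadic $n<m$, and $\beta=3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
{\em Step 1.} We claim that for every parabola $P$, with probability at least $1-C\exp(-cK^\beta)$, some path $\pi$ satisfies
\begin{equation}\label{tube}
P\le\pi\le P+Km\si(m)\quad\text{on }[0,m].
\end{equation}
In the first case this follows from the bound on $\Delta_n$ for the dyadic $n\in[m,2m)$, applied from a state in the middle of the band.

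In the second case we may assume that $K$ is large. We may also assume $m\ge K^{3/2}$, since otherwise $K\si(m)\ge2m$ and the chord of $P$, rounded up, will do. Choose a dyadic $l$ with $K^{3/2}\le m/l<2K^{3/2}$, and put $r=\si(l)\log(4m/l)$. Let $Q$ be any real sequence with constant acceleration $\rho-6r/l$.

We construct a path close to $Q$, starting at $\pi_0=\lfloor Q_0\rfloor$. At time $il$ put
\[V_i=\big\lfloor (Q_{(i+1)l}-\pi_{il})/l-\rho(l-1)/2\big\rfloor,\]
and follow for $l$ steps a path issued from $(\pi_{il},V_i)$ with $|e|\le r$. By $(H_l)$ all these pieces exist with probability at least $1/2$. We have $|\pi_{il}-Q_{il}|\le2lr$ for every $i$. Hence $V_{i+1}-V_i\le\rho l-6r+4r+1\le\rho l-r$, so that the pieces can be glued. The velocities of $\pi$ and $Q$ differ by at most $7r$, and therefore $|\pi-Q|\le9lr$.

If $Q$ has the same endpoints as $P$, then
\[0\le Q-P\le rm^2/l\le m\si(m)(m/l)^{3/5}\log(4m/l)\le Km\si(m)/2 .\]
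Moreover, $lr\le K^{-2}m\si(m)$. So the band \eqref{tube} contains $cK^3$ disjoint tubes of half-width $9lr$ around translates of $Q$. The events that they contain a path are independent, and each has probability at least $1/2$. This proves the claim.

{\em Step 2.} Let $m_0=m$ and $m_{j+1}=\lceil m_j/2\rceil$, until the value $1$ is reached. Put $\lambda_0=0$ and $\lambda_{j+1}=\lambda_j+2K(j+1)\si(m_j)$. Apply \eqref{tube} on $[0,m_j]$, to the parabola $P_u+\lambda_ju$ and with $K(j+1)$ in place of $K$. If all these events occur, minimality gives inductively $\Gamma_{m_j}\le P_{m_j}+\lambda_jm_j$. As $\lambda_j\le CK\si(m)$, this bounds $\alpha^-$. The bound on $\alpha^+$ follows by time reversal.
\end{proof}

\section{The main results}\label{s4}

\begin{Theorem}\label{main}
For every $\chi\in(0,1/2)$ the following statements are equivalent.
\begin{enumerate}
\item[(a)] $\Var H_L=O(L^{2\chi})$.
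\item[(b)] $\rho L-\E H_L=O(L^\chi)$.
\item[(c)] $\E S_L^2=O(L^{3+\chi})$.
\item[(d)] There are $c,C>0$ such that $\P(|H_L-\rho L|>KL^\chi)\le Ce^{-cK}$ for all $K$ and $L$.
\item[(e)] For some $B\geq2$, the gauge $Bn^\chi$ satisfies $(H_n)$ for all dyadic $n$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{hyper}
There is $\chi_0<1/2$, independent of $p$, for which (e) holds.
\end{Theorem}

\begin{Theorem}\label{window}
If (e) holds, and in particular if $\chi=\chi_0$, there is $C$ such that for all $1\le n\le L$
\[\frac1{L-n+1}\sum_{s=0}^{L-n}\E\Big(\sum_{i=s+1}^{s+n}(z_i-\rho)\Big)^2\le C\,n^{2\chi}\log^2(2n).\]
\end{Theorem}

The last bound is uniform in $L$. Hence every local limit of the stationary pile, seen from a uniformly chosen site, is hyperuniform. Theorem \ref{window} is proved in Section \ref{s8}. The first two theorems rest on the five propositions below, in which $n$, $k$ and $T$ are dyadic. The quantities whose existence is asserted depend on the gauge only through its index.

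\begin{Proposition}\label{p1}
Given $k$ and $\e>0$, there are $\e'>0$ and $n_0$ with the following property. Let $n\ge n_0$, assume $(H_l)$ for $l\le n$, and suppose that $\P(F_n>\mu+\e'\si(n))\le\e'$ for some $\mu\in[\E F_n,\rho n]$. Then
\[\mu\ge\rho n-\e\si(n),\qquad\P(U_{kn}>2\si(n))\le\e .\]
\end{Proposition}

\begin{Proposition}\label{p2}
There are $k_*\ge2$, $\e_*>0$ and $T_*$ with the following property. Let $T\ge T_*$, assume $(H_l)$ for $l<T$, and suppose that for $n=T/k_*$
\begin{equation}\label{small}
\P\big(|F_n-\rho n|>\e_*\si(n)\big)\le\e_* .
\end{equation}
Then the bounds in $(H_T)$ hold with $K\si(T)/2$ in place of $K\si(T)$.
\end{Proposition}

\begin{Proposition}\label{p3}
Assume $(H_l)$ for all $l$. Given $\e>0$, there are $\e'>0$ and $n_0$ such that for $n\ge n_0$
\[\P(U_n>\e'\si(n))\le\e'\quad\Longrightarrow\quad\P(F_n<\rho n-\e\si(n))\le\e.\]
\end{Proposition}

\begin{Proposition}\label{p4}
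Given $\e>0$, there are $\delta\in(0,1/10)$ and $B_0$ with the following property. Let $\si(n)=Bn^{1/2-\delta}$ with $B\ge B_0$, and let $T\ge B_0$. If $(H_l)$ holds for $l<T$, then $\Var F_T\le\e\si(T)^2$.
\end{Proposition}

\begin{Proposition}\label{p5}
Assume $(H_l)$ for all $l$. If $\P(F_n>\rho n+\e\si(n))>\e$, then $\E S_L^2\ge c_\e n^3\si(n)$ for some $L\le C_\e n$.
\end{Proposition}

By Chebyshev's inequality and Proposition \ref{p1} with $\mu=\E F_n$, there is $\e_1>0$ such that, for large $n$ and under $(H_l)$ for $l\le n$,
\begin{equation}\label{varsmall}
\Var F_n\le\e_1\si(n)^2\quad\Longrightarrow\quad\eqref{small}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{hyper}]
Take $k_*$ and $\e_1$ for the index $2/5$. Take $\delta$ from Proposition \ref{p4} with $\e=\e_1$, and put $\chi_0=1/2-\delta$. Let $\si(n)=Bn^{\chi_0}$ with $B$ large. We prove $(H_T)$ by induction. It is trivial for $T\le B$. For $T>B$, Proposition \ref{p4} at the scale $T/k_*$ and \eqref{varsmall} give \eqref{small}, and Proposition \ref{p2} gives $(H_T)$.
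\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{HF} and \eqref{sand}, (e) implies (d), and (d) implies (a) and (b).

Let us deduce (c) from (e). Put $j=\lfloor\rho L-K\si(L)\rfloor$. With probability at least $1-Ce^{-cK}$, the path $u^N$ is issued from $(N,-j)$. Its excess at time $L$ is then $j-\rho L$. By \eqref{t2}, it follows that $\max_t|v_t+\rho(L-t)|$ has $L^2$ norm at most $C\si(L)$. So $u^N-N$ is uniformly close to a deterministic parabola, with an error of $L^2$ norm at most $CW$, where $W=\lceil L\si(L)\rceil$. Since $S(N)\ge0$,
\[W\,\E S_L^2\le\E\Big(\sum_{N=0}^{W-1}S(N)\Big)^2=\E\Big(\sum_{t=1}^L(u^W_t-u^0_t)\Big)^2\le CL^2W^2,\]
which is (c).

It remains to derive (e) from each of (a), (b) and (c). By Theorem \ref{hyper} we may assume $\chi<\chi_0$. Consider the gauges of index $\chi$
\[\si_\eta(n)=Bn^\chi+\eta\, n^{\chi_0}.\]
For large $\eta$ they satisfy $(H_n)$ at all scales. We claim that there is $B$, independent of $\eta$, such that this property passes from $\si_\eta$ to $\si_{\eta/2}$. Letting $\eta\to0$ then gives (e).

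The scales $T\le B$ are trivial, and $\si_\eta/2\le\si_{\eta/2}\le\si_\eta$. So by Proposition \ref{p2} it is enough to check \eqref{small} for $\si=\si_\eta$ and $n\ge B/k_*$.

{\em Case (a).} Here $\Var F_n=O(\si(n)^2/B^2)$, and \eqref{varsmall} applies for large $B$.

{\em Case (b).} Suppose that $\Var F_n>\e_1\si(n)^2$. Gluing $k$ optimal paths gives $\Sigma-kd_n\le U_{kn}$, where $\Sigma$ is a sum of $k$ independent copies of $F_n-\E F_n$. By H\"older's inequality and \eqref{sand},
\[c\,\e_1^{3/2}\sqrt k\,\si(n)\le\frac{(\E\Sigma^2)^{3/2}}{2(\E\Sigma^4)^{1/2}}\le\E\Sigma_+\le kd_n+2k^{\chi_0}\si(n).\]
Since $\chi_0<1/2$, a large fixed $k$ gives $d_n\ge c\si(n)\ge cBn^\chi$. This contradicts (b) for large $B$. So \eqref{varsmall} applies again.

{\em Case (c).} Fix $\e''>0$. By Proposition \ref{p5} and (c), if $B$ is large then
\begin{equation}\label{ups}
\P(F_l>\rho l+\e''\si(l))\le\e''\qquad\text{for all dyadic }l.
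\end{equation}
Take $\e'$ from Proposition \ref{p3} with $\e=\e_*/2$, and a dyadic $k$ with $2k^{-\chi}\le\e'$. If $\e''$ is small, Proposition \ref{p1} at the scale $l=n/k$, with $\mu=\rho l$, gives $\P(U_n>\e'\si(n))\le\e'$. Proposition \ref{p3} and \eqref{ups} now yield \eqref{small}.
\end{proof}

\section{Proof of Propositions \ref{p1}, \ref{p2} and \ref{p3}}\label{s5}

In this section we write $\si=\si(n)$.

\subsection{Proof of Proposition \ref{p1}}

Let $\lambda\ge1$. For an $n$-box $b$ put
\[\xi(b)=\frac\lambda\si\Big(\max_{(x,v)\in b}F_n(x,v)-\mu\Big)_+ .\]
Cover $b$ by $4\theta^{-2}$ boxes of scale $\theta n$ and apply Lemma \ref{over} to each of them. If first $\theta$ and then $\e'$ are chosen small, $\xi(b)$ is as small in probability as we wish. Moreover $\xi(b)\le\lambda(2+U(b)/\si)$, which has super-exponential tails by \eqref{t2}. So we can ensure that $\E e^{\xi(b)}\le2$.

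Every path in Lemma \ref{animal} satisfies $e_{jn}\le j(\mu-\rho n)+(\si/\lambda)\sum_{q<j}\xi_q(b_q)$. Hence for each $j$, with probability at least $1-e^{-x}$, all of them satisfy
\begin{equation}\label{lin}
e_{jn}\le j(\mu-\rho n)+C\si(j+x)/\lambda+(e_{jn})_-/4 .
\end{equation}
Apply this to a path realizing $F_{jn}$ and let $j\to\infty$. We get $\rho n-\mu\le C\si/\lambda$, which is the first assertion for large $\lambda$.

For the second one, stop at the first time at which a path issued from the $kn$-box has excess larger than $2\si$. By $(H_n)$, with conditional probability at least $1/2$ it can be continued to the next multiple of $n$ with excess larger than $\si$. By \eqref{lin}, $\P(U_{kn}>2\si)\le8k^3e^{-x}$ whenever $\lambda\ge C(k+x)$. We choose $x$ and then $\lambda$ large. \qed

\subsection{Proof of Proposition \ref{p2}}

By \eqref{t2} the required bounds hold for all $K$ larger than some $K_0$. So it suffices to show that $U_T$ and $\Delta_T$ each exceed $\si(T)/2$ with probability at most $e^{-K_0}$. By \eqref{t2} again, we can fix $k_*$ such that
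\[2\si\le\si(T)/2,\qquad k_*\,\P(Z_n>\si(T)/4)\le e^{-K_0}/2 .\]
For small $\e_*$, the bound on $U_T$ follows from Proposition \ref{p1} with $\mu=\rho n$. Gluing $k_*$ paths, each of maximal gain over its block, we obtain
\[\Delta_T\le3\sum_{q<k_*}|F_n^{(q)}-\rho n|+\max_{q<k_*}Z_n^{(q)},\]
where $F^{(q)}_n$ and $Z^{(q)}_n$ are copies of $F_n$ and $Z_n$. For small $\e_*$ this gives the bound on $\Delta_T$. \qed

\subsection{Proof of Proposition \ref{p3}}

Fix a small dyadic $\theta$, let $m$ be a large dyadic integer, and put $k=m^8$. With probability at least $0.6$, some path issued from $(0,0)$ has $|e_t|\le\si(kn)\le m^4\si$ for $t\le kn$. Its states at the times $qn$ lie in a deterministic family of at most $Ck^3$ boxes of scale $n$. If $\e'$ is small, then with probability at least $0.9$ all these boxes have $U,U^*\le\si/k$.

Suppose that both events occur, and divide the $k$ blocks into $m^7$ groups of $m$ consecutive blocks. Over some group the excess decreases by at most $2\si/m^3$. By the bounds on $U$ and $U^*$, it stays within $3\si/m^3$ of its initial value throughout that group.

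Round the initial state of the group to a grid of mesh $(n\si/m^3,\si/m^3)$. There are at most $m^C$ choices for the group and the grid point. Given this choice, the states at the beginning of the $m$ blocks are known up to $5n\si/m^2$ in position and $4\si/m^3$ in velocity. For large $m$ they therefore lie in deterministic $\theta n$-boxes. From each of these boxes some path gains at least $\rho n-6\si/m^3$ in $n$ steps.

Let $\pi$ be the largest probability, over all $\theta n$-boxes, of the existence of such a path. The blocks are independent, so $m^C\pi^m\ge1/2$. Hence $\pi\to1$ as $m\to\infty$. By Lemma \ref{over},
\[\P\big(F_n\ge\rho n-6\si/m^3-6\theta^{a/2}\si\big)\ge\pi-2\exp(-\theta^{-a/2}).\]
It remains to choose $\theta$ small and then $m$ large. \qed

\section{Proof of Proposition \ref{p4}}\label{s6}

Let $R$ be a large multiple of $8$, and put $\delta=1/R$ and $\chi=1/2-\delta$. All constants in this section are absolute. We set
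\[M_t=\E[F_T|\F_t],\qquad h_j=2^{j-R}T,\qquad b=\si(T)^2/T .\]
We take $B_0\ge2^R$, so that the $h_j$, $0\le j\le R$, are integers. For $h_0\le h\le T$ we have
\begin{equation}\label{flat}
bh\le\si(h)^2\le4bh .
\end{equation}

\subsection{Comparison with a deterministic block}

For $1\le t\le T$, consider the sequences $\gamma$ issued from $(0,0)$ which are admissible at all times except possibly $t$, and have $v_T\ge0$. Let $X^t$ be the maximum of
\[\omega(t,\gamma_t)-(v_t-v_{t-1})\]
over these sequences. Adding $kr_t$ to $\gamma$ shows that $X^t\ge k$ if and only if $F_T\ge k$ in an environment that is sheared after time $t$. Thus
\begin{equation}\label{cut}
\E[X^t|\F_t]=M_t,\qquad X^t\overset d=F_T .
\end{equation}
Choose a maximizer measurably, and read it forwards and backwards from time $t$:
\[e^+_u=v_{t+u}-v_t-\rho u,\qquad e^-_u=v_{t-1}-v_{t-1-u}-\rho u .\]
For $1\le h\le t\wedge(T-t)$, let $\bar e^\pm$ be the average of $e^\pm_u$ over $0\le u<h$. Put
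\[Y^\pm=\max\{0,\ e^\pm_{h-1}-\bar e^\pm/2,\ \bar e^\pm/2\},\qquad Y(t,h)=(3+2Y^++2Y^-)/\si(h).\]

\begin{Lemma}\label{comp}
Let $s=t-h$. There is an $\F_s$-measurable variable $\bar M$ such that
\begin{gather}
\P\big(M_{t+h}\le\bar M-K\si(h)\,\big|\,\F_s\big)\le Ce^{-cK^3},\label{low}\\
M_t\le\bar M+\si(h)\,\E[Y(t,h)|\F_t].\label{up}
\end{gather}
\end{Lemma}

\begin{proof}
Let $f(x)$ be the largest $v_s$ over the paths issued from $(0,0)$ with $\gamma_s=x$, and $-\infty$ if there is none. Let $g(x')$ be the smallest $v_{t+h-1}$ over the paths on $[t+h-1,T+1]$ with $\gamma_{t+h}=x'$ and $v_T\ge0$. The process $g$ is bounded and stationary, and depends only on the columns from $t+h$ on.

Let $v^-(x,x')$ and $v^+(x,x')$ be the first and the last velocity of the parabola from $(s,x)$ to $(t+h,x')$. For integers $i,j$ define the event
\[A(i,j)=\big\{\exists\,x,x':\ v^-(x,x')+i\le f(x),\ \ v^+(x,x')-j\ge g(x')\big\}.\]
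It does not depend on the columns in $(s,t+h)$. Replacing $x'$ by $x'+2hi$ adds $i$ to both $v^-$ and $v^+$. By stationarity of $g$, we can therefore write $\P(A(i,j)|\F_s)=\phi(i+j)$. Here $\phi(k)$ is the probability that a certain bounded integer variable is at least $k$. We let $\bar M$ be the mean of that variable.

To prove \eqref{low}, fix integers $r\ge0$ and $k$. On $A(r,r+k)$, let $j\ge r$ be the largest integer for which $A(j,j+k)$ occurs, and choose a witness $(x,x')$ as a function of $f$ and $g$. If the minimal path between these endpoints has $\alpha^\pm\ge-j$, it can be glued at both ends, and then $X^{t+h}\ge k$. The witness is independent of the columns in $(s,t+h)$. So Lemma \ref{steer} gives
\[\P\big(A(r,r+k),\,X^{t+h}<k\,\big|\,\F_s\big)\le C\sum_{j\ge r}e^{-c(j/\si(h))^3}\big(\phi(2j+k)-\phi(2j+k+2)\big).\]
The differences of $\phi$ add up to $2$ when summed over $k$. The variable $\max\{k:A(r,r+k)\}$ has conditional mean $\bar M-2r$ given $\F_{t+h-1}$. Hence, by \eqref{cut} and Jensen's inequality,
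\[\E\big[(\bar M-2r-M_{t+h-1})_+\,\big|\,\F_s\big]\le C\si(h)e^{-c(r/\si(h))^3}.\]
Together with Markov's inequality and \eqref{incr}, this gives \eqref{low}.

To prove \eqref{up}, take the maximizer of $X^t$, and let $x=\gamma_s$ and $x'=\gamma_{t+h}$. Averaging its velocities over $[s,t+h)$, we find
\begin{align*}
v^-(x,x')-v_s&=\tfrac12(v_t-v_{t-1}-\rho)+e^-_{h-1}-\tfrac12\bar e^-+\tfrac12\bar e^+,\\
v_{t+h-1}-v^+(x,x')&=\tfrac12(v_t-v_{t-1}-\rho)+e^+_{h-1}-\tfrac12\bar e^++\tfrac12\bar e^- .
\end{align*}
Both quantities are at most $(1-X^t)/2+Y^++Y^-$. So $J=\max\{j:A(j,j)\}$ satisfies $X^t\le2J+\si(h)Y(t,h)$. Since $\P(J\ge j|\F_t)=\phi(2j)$, we have $\E[2J|\F_t]\le\bar M$. Now \eqref{up} follows from \eqref{cut}.
\end{proof}

The maximizer is selected among many candidates, so $Y(t,h)$ could be large at a given scale. The next lemma shows that it cannot be large at most scales.

\begin{Lemma}\label{share}
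For every $t$, summing over the $j\geq0$ with $h_j\le t\wedge(T-t)$, we have
\[\E\Big(\sum_jY(t,h_j)^2\Big)^2\le CR^2 .\]
\end{Lemma}

\begin{proof}
We treat $Y^+$. The argument for $Y^-$ is the same after time reversal. Put $\si_i=\si(h_i)$ and $\kappa=1/(1-\chi)$. We count time from $t$, and set $\tau_{-1}=0$ and $\tau_i=h_i-1$.

{\em Step 1: a fixed box.} Fix an $h_0$-box at time $0$, and the parabola starting from one of its states. Call a state $(i,K)$-close if it differs from this parabola by at most $Kh_i\si_i$ in position and $K\si_i$ in velocity. The forward and backward gains of a path on $[\tau_{i-1},\tau_i]$ are the maxima over this interval of $e_u-e_{\tau_{i-1}}$ and of $e_{\tau_i}-e_u$.

Let $\xi_i\ge0$ be the smallest number such that, for all $K\ge1$, the quantity $(\xi_i+\sqrt K)\si_i$ bounds the forward gain of every path that is $(i,K)$-close at time $\tau_{i-1}$, and the backward gain of every path that is $(i,K)$-close at time $\tau_i$. The $\xi_i$ depend on disjoint sets of columns. The $(i,K)$-close states are covered by $CK^2$ boxes of scale $h_i$, so \eqref{t2} gives
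\[\P(\xi_i>x)\le Ce^{-cx^\kappa}.\]

Take a path whose state at time $0$ is in the box. Let $G_j$ be the sum of its forward and backward gains over the intervals $i\le j$, and let $D_j=(e_{\tau_j})_-$. Then $|e_u|\le G_j+D_j$ for $u\le\tau_j$. Consequently
\[G_j\le2\sum_{i\le j}\si_i\Big(\xi_i+\sqrt{2+(G_j+D_j)/\si_i}\Big)\le2\sum_{i\le j}\si_i\xi_i+C\si_j+\frac{G_j+D_j}2 .\]
This means that
\[G_j\le\Xi_j+D_j,\qquad \Xi_j:=C\si_j+4\sum_{i\le j}\si_i\xi_i .\]
If $\bar e$ is the average of $e$ on $[0,\tau_j]$, it follows that $e_{\tau_j}-\bar e/2\le(e_{\tau_j}+G_j)/2\le\Xi_j$. Moreover, for $u\in[\tau_{i-1},\tau_i]$, with $\Xi_{-1}=D_{-1}=0$,
\[e_u\le\Xi_{i-1}-D_{i-1}+\si_i\Big(\xi_i+\sqrt{2+(\Xi_{i-1}+2D_{i-1})/\si_i}\Big)\le C\,\Xi_i .\]
So $Y^+\le C\Xi_j$ at the scale $h_j$, provided that the state of the maximizer at time $t$ lies in the box. By Young's convolution inequality,
\[\sum_j(\Xi_j/\si_j)^2\le CR+C\sum_i\xi_i^2\le CR+C\Big(\sum_i\xi_i^\kappa\Big)^{1+2\delta}.\]
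For $x\ge1$, independence gives $\sum\xi_i^\kappa\le CRx$ with probability at least $1-2^{-5Rx}$. As $R^{2\delta}\le C$, the last display is then at most $CRx^2$.

{\em Step 2: the relevant boxes.} Let $K=2^{Rx}$ and $k=\lfloor\rho T-K\si(T)\rfloor$. By \eqref{cut} and \eqref{t2}, we have $|X^t-\rho T|\le K\si(T)$ except with probability $Ce^{-cK}$. In that case $\gamma+kr_t$ is admissible in a deterministically sheared environment, and its final velocity is at least $k$. We apply the bound on $Z_T$ in that environment. Except with probability $Ce^{-cK}$, we get $|v_u-\rho u|\le CK\si(T)$ for all $u<t$.

Since $v_t=v_{t-1}+\omega(t,\gamma_t)-X^t$, the pairs $(\gamma_t,v_t)$ and $(\gamma_t,v_{t-1})$ then lie in a deterministic family of at most $CK^22^{2R}\le C2^{4Rx}$ boxes of scale $h_0$. A union bound gives
\[\P\Big(\sum_jY(t,h_j)^2>CRx^2\Big)\le C2^{-Rx},\qquad x\ge1,\]
and the lemma follows.
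\end{proof}

\subsection{Bounds for the quadratic variation}

Let $V(s,t)=\sum_{s<u\le t}\E[(M_u-M_{u-1})^2|\F_{u-1}]$. We use two standard inequalities \cite{burk}. The first is $\E V(s,t)^2\le C\,\E(M_t-M_s)^4$. The second says that, for variables $X_i\ge0$ and times $s_i$,
\begin{equation}\label{dd}
\Big\|\sum_i\E[X_i|\F_{s_i}]\Big\|_2\le2\,\Big\|\sum_iX_i\Big\|_2 .
\end{equation}
Lemma \ref{comp} bounds $M_t-\bar M$ on both sides, because $M_t=\E[M_{t+h}|\F_t]$. With \eqref{flat} and Lemma \ref{share}, we obtain for $h=h_j\le t\wedge(T-t)$
\begin{equation}\label{v1}
\E[V(t-h,t)|\F_{t-h}]\le Cbh\,\E[1+Y(t,h)^2|\F_{t-h}],\qquad\|V(t-h,t)\|_2\le CRbh .
\end{equation}

Put $T'=h_{3R/4}$. By \eqref{v1}, $\E V(0,T')\le CRbT'$. At the other end, $F_T-F_{T-T'}-\rho T'$ is bounded below by a copy of $-\Delta_{T'}$. It is bounded above by the variable $U$ of the $T'$-box that contains the state of an optimal path at time $T-T'$. As in Step 2, this box belongs to a deterministic family of $C2^{4Rx}$ boxes, except with probability $C2^{-Rx}$. So the difference has $L^2$ norm at most $CR\si(T')$. Hence
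\begin{equation}\label{ends}
\E V(0,T')+\E V(T-T',T)\le CR^22^{-R/4}\,bT .
\end{equation}

Now put $l=h_{R/2}$. We claim that for every interval $(ql,(q+1)l]$ contained in $[T'/4,T-T'/4]$,
\begin{equation}\label{v2}
\|V(ql,(q+1)l)\|_2\le Cbl .
\end{equation}
For $1\le j\le R/4$ this variable is at most $(h_0/h_j)\sum_tV(t-h_j,t)$, where $t$ runs over the multiples of $h_0$ in $(ql,(q+1)l+h_j)$. Split each term into its conditional mean given $\F_{t-h_j}$ and a remainder. For $t$ in a fixed class modulo $h_j$ the remainders are orthogonal. By \eqref{v1} their total contribution in $L^2$ is at most $CRb\sqrt{lh_j}\le Cbl$. We average the conditional means over $j$. By \eqref{v1}, \eqref{dd} and Lemma \ref{share}, the $L^2$ norm of the result is at most
\[Cbh_0\sum_t\Big\|1+\frac1R\sum_{j\le R/4}Y(t,h_j)^2\Big\|_2\le Cbl .\]
This proves \eqref{v2}.

\subsection{Conclusion of the proof}

Let $t$ be a multiple of $l$ in $[T'/2,T-T'/2]$, and let $h=h_j$ with $R/2\le j\le5R/8$. We write $\langle\cdot\rangle$ for the expectation averaged over all such pairs $(t,j)$. With $s=t-h$, and $\bar M$ as in Lemma \ref{comp}, define
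\[Q=\frac{V(s,s+2h)}{2bh},\qquad Q'=\frac{V(s-2h,s)}{2bh},\qquad I=\frac{M_{s+2h}-M_s}{\sqrt{2bh}},\qquad A=\frac{(M_s-\bar M)_+}{\sqrt{2bh}} .\]
The variables $Q'$ and $A$ are $\F_s$-measurable. We have
\begin{equation}\label{avg}
\E V(T',T-T')\le bT\langle Q'\rangle,\qquad\langle Q'^2\rangle\le C,\qquad\langle A\rangle\le C,\qquad\langle(Q-Q')^2\rangle\le C/R .
\end{equation}
The first bound is obtained by counting windows, and the second follows from \eqref{v2}. The third follows from \eqref{up} and Lemma \ref{share}.

For the last one, note that $Q-Q'$ is a convolution of the sequence $V(ql,(q+1)l)/(bl)$, which we set equal to zero outside the range of \eqref{v2}. With $m=2h_j/l$, the Fourier multiplier at $\vartheta\in[-\pi,\pi]$ has modulus
\[\frac{|1-e^{im\vartheta}|^2}{m|1-e^{i\vartheta}|}\le C\min\big(m|\vartheta|,(m|\vartheta|)^{-1}\big).\]
The squares of these quantities have a bounded sum over $j$. Plancherel's identity and \eqref{v2} give the bound.

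Fix $\eta\in(0,1)$ and a large $\Lambda$, and put $K=\Lambda\eta/16$. Let $I^*$ and $Q^*$ be the analogues of $I$ and $Q$ for the martingale stopped just before $V(s,\cdot)$ exceeds $4bh/\eta$. Set
\[\mathcal E=\exp\big(-\Lambda I^*-\Lambda^2Q^*/4\big).\]
If $B_0$ is large, then $\lambda=\Lambda/\sqrt{2bh}\le1/2$. A centered variable $X$ with $|X|\le1$ satisfies
\[\E e^{-\lambda X}\ge\exp(\lambda^2\E X^2/4),\qquad \E e^{-2\lambda X}\le\exp(4\lambda^2\E X^2).\]
By \eqref{incr}, it follows that $\E[\mathcal E|\F_s]\ge1$ and $\|\mathcal E\|_2\le e^{4\Lambda^2/\eta}$.

Consider the $\F_s$-measurable event $\Omega=\{2\eta\le Q'\le1/\eta,\ A\le K\}$. If $\Omega$ occurs, $|Q-Q'|\le\eta$ and $I>-2K$, then the martingale is not stopped and $\mathcal E\le e^{-\Lambda^2\eta/8}\le1/2$. By \eqref{low}, $\P(\Omega,\,I\le-2K)\le Ce^{-cK^3}$. Since $\P(\Omega)\le\E[\mathcal E;\Omega]$, the Cauchy--Schwarz inequality gives
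\[\P(\Omega)\le2e^{4\Lambda^2/\eta}\Big(\eta^{-2}\,\E(Q-Q')^2+Ce^{-cK^3}\Big)^{1/2}.\]
Finally, $Q'\le2\eta+\eta Q'^2+\eta^{-1}(1_\Omega+A/K)$. So \eqref{avg} yields
\[\langle Q'\rangle\le C\eta+\frac C{\Lambda\eta^2}+\frac C\eta\,e^{4\Lambda^2/\eta}\Big(\frac1{\eta^2R}+e^{-c\eta^3\Lambda^3}\Big)^{1/2}.\]
We choose $\eta$ small, then $\Lambda$ large, then $R$ large, and lastly $B_0$. The right-hand side becomes arbitrarily small. By \eqref{ends} and \eqref{avg}, $\Var F_T=\E V(0,T)\le\e\,bT=\e\si(T)^2$. \qed

\section{Proof of Proposition \ref{p5}}\label{s7}

We reverse time, so that the open end of the pile is at time $0$. Then $u^N$ has $v_0=0$ and $u^N_{L+1}=N$. It lies below every path with $v_0\le0$ and $\gamma_{L+1}\ge N$ on $[1,L]$. We use the moving coordinates $(y_t,w_t)$, and we put
\[\tau=kn,\qquad V=k\si(n),\qquad W=A\tau V,\qquad L=(m+1)\tau .\]
The constants $A$, $m$ and $k$ are chosen large in this order, depending on $\e$, with $m$ and $k$ dyadic.

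{\em Step 1: the columns up to $\tau$.} By \eqref{t2} there is $K=K(\e)$ such that, with probability at least $\e/2$, some path issued from $(0,0)$ has $e_n>\e\si(n)$ and $|e_t|\le K\si(n)$ for $t\le n$. Let $E_1$ be the event that some path $\gamma$ issued from $(0,0)$ has
\[w_\tau\ge\e V,\qquad|w_t|\le KV\quad\text{for }t\le\tau .\]
By gluing, $\P(E_1)\ge(\e/2)^k$. If $A\ge2K$, this event depends only on the thresholds in the strip $|y|\le W/2$.

Let $E_2$ be the event that no path with $v_0=0$ and $W\le y_t\le4W$ for all $t\le\tau$ has $w_\tau>\e V/2$. It is independent of $E_1$. The initial states in question are covered by $CAk$ boxes of scale $\tau$, and $V\ge\sqrt k\,\si(\tau)$. So $(H_\tau)$ gives $\P(E_2)\ge1/2$ for large $k$.

Let $E_3$ be the event that, for every $x\in\Z$, all paths issued from $(x,0)$ satisfy
\begin{equation}\label{e3}
\max_{u\le t}|w_u|\le2(w_t)_-+\frac{W+|x|}{20\tau},\qquad t\le\tau .
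\end{equation}
Summing \eqref{t1} over the $\tau$-boxes gives $\P(E_3^c)\le Ce^{k-cAk}$. For large $A$ we conclude that
\[\P(E_1\cap E_2\cap E_3)\ge(\e/2)^k/4.\]

{\em Step 2: the remaining columns.} Put $l=m\tau$, and condition on $\F_\tau$. With probability at least $0.6$, the path $\gamma$ can be continued in such a way that
\[y_{L+1}\ge-W/2+(l+1)(\e V-\si(l)).\]
Consider next the paths with $y_\tau\le3W$ and $w_\tau\le\e V/2$. They are issued at time $\tau$ from a row of $l$-boxes, numbered $i=0,1,\dots$ from the right. With probability at least $0.9$, the box $i$ has $U\le(5+i/2)\si(l)$ for every $i$. All these paths then have
\[y_{L+1}\le3W+(l+1)(\e V/2+5\si(l)).\]
Take $m\ge16A/\e$. Then take $k$ so large that $6\si(l)\le6\sqrt{mk}\,\si(n)\le\e V/4$. Now all these paths end below $\gamma$. Let $E$ be the event that $E_1$, $E_2$, $E_3$ and the two events of this step occur. We have $\P(E)\ge c_\e$.

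{\em Step 3: a skipped strip.} We claim that on $E$ every $u^N$ either has $y_t\le3W/2$ for all $1\le t\le\tau$, or has $y_t>2W$ for all these $t$.

If $N\le\gamma_{L+1}$, then $u^N\le\gamma$ and the first alternative holds. If $N>\gamma_{L+1}$, let $x=u^N_0$ and $r=(W+|x|)/20$. By Step 2 we are in one of two cases.

Suppose first that $y_\tau>3W$. If $y_t\le2W$ for some $t<\tau$, then $w_{t'}\ge0$ for some $t'\in[t,\tau)$. By \eqref{e3} we get $x\le2W+r$ and $y_\tau\le x+r$. These two bounds imply $y_\tau<3W$, a contradiction. So the second alternative holds.

Suppose next that $y_\tau\le3W$ and $w_\tau>\e V/2$. By \eqref{e3}, $|y_t-x|\le r$ for all $t\le\tau$. In particular the path stays below $4W$. Because of $E_2$, it must go below $W$ at some time. Then $x\le W+r$, and so $y_t\le x+r\le3W/2$ for all $t\le\tau$. The claim is proved.

{\em Step 4: the avalanche.} Both alternatives occur as $N$ varies, and $u^N$ is nondecreasing in $N$. So on $E$ there is an $N$ such that $u^N$ passes below the strip $3W/2<y\le2W$ and $u^{N+1}$ passes above it. In particular $S(N)\ge\tau W/2$.

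For $1\le t\le\tau$, fix an integer position $x_t$ in the strip at time $t$. By translation invariance,
\begin{align*}
c_\e&\le\sum_{N\in\Z}\P\big(u^N_t<x_t\le u^{N+1}_t,\ S(N)\ge\tau W/2\big)\\
&=\E\big[u^1_t-u^0_t\,;\ S(0)\ge\tau W/2\big].
\end{align*}
Summing over $t$ gives $\E[S_L;\,S_L\ge\tau W/2]\ge c_\e\tau$. Therefore $\E S_L^2\ge c_\e\tau^2W/2\ge c_\e n^3\si(n)$. \qed

\section{Proof of Theorem \ref{window}}\label{s8}

Let $\si(n)=Bn^\chi$ be as in (e). Fix a state at time $s$, and consider the minimal paths on $[s,s+n+1]$ that have this state and accelerations in $[0,2]$. Let $\xi$ be the maximum of $|e_n|$ over them. They have at most $(n+1)^2$ possible endpoints, and $e_n=\alpha^-+\alpha^+$. By (e) and Lemma \ref{steer},
\begin{equation}\label{win}
\P(\xi>K\si(n))\le Cn^2e^{-cK}.
\end{equation}
For the path $u^0$ of Lemma \ref{odo}, $e_n$ is the window sum that we have to estimate. This path has at most $CL^3$ possible states at a given time. So every window sum has second moment at most $C\si(n)^2\log^2(2L)$. This proves the theorem for $n\ge L^{1/4}$.

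Let $n<L^{1/4}$. Fix a residue of $s$ modulo $n$, which gives $k\le L/n$ disjoint windows. Call a pair formed by a window and a state {\em bad} if $\xi>A\si(n)\log(2n)$. By \eqref{win}, this has probability at most $\e n^{-11}$, where $\e\to0$ as $A\to\infty$. Bad events for different windows are independent. Let $\mathcal N$ be the number of bad pairs visited by $u^0$.

We sum over the possible lists of these pairs. There are at most $CL^4$ choices for the first one. Given one pair, there are at most $C(gn)^3$ possible states $g$ windows later, and the gaps $g$ add up to at most $k$. Hence, for large $A$,
\[\E\exp(\mathcal N-k/n^2)\le1+CL^4\sum_{j\ge0}\Big(C\e n^{-11}\sum_{g\ge1}(gn)^3e^{-g/n^2}\Big)^j\le CL^4 .\]
By Jensen's inequality, $\E\mathcal N\le k/n^2+C\log L$. A window sum never exceeds $2n$ in absolute value. Summing over the $n$ residues, we get
\[\sum_{s=0}^{L-n}\E\Big(\sum_{i=s+1}^{s+n}(z_i-\rho)\Big)^2\le CL\,\si(n)^2\log^2(2n)+CL+Cn^3\log L .\]
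Since $n<L^{1/4}$, the theorem follows. \qed

\appendix
\section{The least action principle}\label{app}

We prove Lemma \ref{odo}. It combines the interface representation of \cite{pb,pr}, the description of the stationary state in \cite{dhar}, and the least action argument of \cite{flp}.

Let $\omega(i,x)$ be the threshold of site $i$ after $x$ topplings. Add $N\ge L(L+1)$ grains to the empty pile. If site $i$ has toppled $u_i$ times, then by \eqref{rule}
\[z_i=u_{i-1}-2u_i+u_{i+1},\qquad u_0=N,\qquad u_{L+1}=u_L .\]
So the final toppling counts form an admissible path, with accelerations in $\{0,1,2\}$.

Let $\gamma$ be any path with $\gamma_0=N$ and $\gamma_{L+1}=\gamma_L$. Its accelerations are at most $2$, so $\gamma\ge N-L(L+1)\ge0$. Suppose that at some moment $u\le\gamma$ and $u_i=\gamma_i$. Then $z_i$ is at most the acceleration of $\gamma$ at $i$, hence at most $\omega(i,u_i)$, and site $i$ is stable. Thus $u$ never exceeds $\gamma$, and the final counts form the smallest such path $u^N$.

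By translation of the environment, $u^N$ exists for every $N\in\Z$, and the joint law of its accelerations and of the thresholds $\omega(i,u^N_i)$ does not depend on $N$. This law is therefore stationary, and the stationary law is unique \cite{dhar}. For large $N$, $S(N)$ is the size of the avalanche caused by the grain $N+1$, so it has the law of $S_L$.

Finally, lowering an endpoint preserves admissibility. If $\gamma_0\ge N$ and $\gamma_{L+1}\ge\gamma_L$, we can thus replace $\gamma_0$ by $N$ and $\gamma_{L+1}$ by $\gamma_L$, and we obtain $u^N\le\gamma$ on $[1,L]$. This comparison also shows that $u^N$ is minimal and nondecreasing in $N$. \qed

\end{document}
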